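\documentclass[11pt]{amsart}

\usepackage{amsmath,amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{{\mathbb Z}}

\title{Measurements of Riemannian surfaces below the square root bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a closed orientable Riemannian surface of area $A$ and diameter $d$ can be mapped onto a trivalent graph with fibers of length at most $C A^{0.382}\min(d,\sqrt A)^{0.236}$, whatever its genus. The same bound holds for the curves of a pants decomposition. It follows that a random hyperbolic surface of genus $g$ has a pants decomposition by curves of length at most $g^{0.382}$. The bound $C\sqrt g$ conjectured by Buser for all hyperbolic surfaces is the extreme case of the inequality.
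\end{abstract}

\maketitle

\section{Introduction}

This article is about the lengths of the curves needed to take apart a closed surface of arbitrary genus. All surfaces are orientable. We write $A(\cdot)$ for area and $|\cdot|$ for length, and we consider two measurements of a closed connected Riemannian surface $M$.

The \emph{$\theta$-width} $W_\theta(M)$ was introduced in genus zero by F. Balacheff \cite{Bal15}. It is the infimum of the $L$ for which $M$ maps continuously onto a finite graph with vertices of degree $1$ or $3$, with fibers of length at most $L$, the fibers being points over vertices of degree $1$, circles over interior points of edges, and $\theta$-graphs over vertices of degree $3$. In genus at least $2$, the \emph{Bers length} $B(M)$ is the infimum of the $L$ for which $M$ has a pants decomposition by curves of length at most $L$.

We compare these quantities with the area and with the \emph{essential radius}
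$$
\rho(M)=\inf\{\rho>0 : \text{the complement of some ball of radius $\rho$ has area at most } \rho^2\}.
$$
Note that $\rho(M)$ is at most the diameter, and at most $\sqrt{A(M)}$. Put
$$
\beta_0=\frac{3-\sqrt5}{2}=0.38196\ldots
$$
Here is our main result.

\begin{theorem}\label{th:main}
For every $\beta\in(\beta_0,1/2]$ there is a constant $C$ such that, for every closed connected Riemannian surface $M$, both $W_\theta(M)$ and $B(M)$ are at most
$$
C\,\rho(M)^{1-2\beta}\,A(M)^{\beta}.
$$
\end{theorem}

For two-spheres, Balacheff \cite{Bal15} proved $W_\theta\le 7.6\sqrt A$, following work of L. Guth \cite{Gu05} and Y. Liokumovich \cite{Li14}. In genus $g$ the known bound was $B\le C\sqrt{gA}$, see \cite{BS10,BPS12}, and Guth \cite{Gu10} raised the question of a bound independent of the genus for the fibers of maps to graphs. The case $\beta=1/2$ of Theorem \ref{th:main} gives such a bound, namely $C\sqrt A$. The main point of the theorem is that $\beta$ can be taken less than $1/2$. The bound $C\sqrt A$ then improves by a power of $\rho(M)/\sqrt{A}$, so curves of length comparable to $\sqrt A$ are needed only when $\rho(M)$ is itself comparable to $\sqrt A$.

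There is a similar estimate which does not involve the area.

\begin{theorem}\label{th:genus}
For every $\beta>\beta_0$ there is a constant $C$ such that, for every closed Riemannian surface $M$ of genus $g$ and diameter $d$, both $W_\theta(M)$ and $B(M)$ are at most $C\,d\,(g+1)^\beta$.
\end{theorem}

We now turn to hyperbolic surfaces. P. Buser showed that their Bers length can be as large as $\sqrt{6g}-2$, and conjectured that it is always $O(\sqrt g)$, see \cite[Chapter 5]{Bu92}. Balacheff and H. Parlier \cite{BP12} proved the conjecture for hyperelliptic surfaces, as well as its analogue for punctured spheres. The general upper bounds in the literature are linear in $g$, see \cite{Bu92,Pa24}. For the sum of the lengths, Parlier \cite{Pa26} recently obtained $O((g\log g)^{3/2})$. Theorem \ref{th:main} gives the conjectured bound, and a polynomially better one as soon as the surface has some expansion.

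\begin{theorem}\label{th:hyp}
There is a constant $C$ such that every closed hyperbolic surface $X$ of genus $g$ and Cheeger constant $h(X)$ satisfies
$$
B(X)\le C\min\left\{\sqrt g,\; g^{0.382}\,h(X)^{-1/4}\right\}.
$$
\end{theorem}

For instance $B(X)=O(g^{0.382})$ for the congruence covers of a closed arithmetic surface, which have a uniform spectral gap. For random surfaces, M. Mirzakhani \cite{Mi13} proved that the Cheeger constant exceeds a fixed positive number with probability tending to $1$. Guth, Parlier and R. Young \cite{GPY11} proved that, with probability tending to $1$, every pants decomposition has total length at least $g^{7/6-\epsilon}$. Hence we have the following.

\begin{theorem}\label{th:random}
Let $X$ be a random hyperbolic surface of genus $g$ for the Weil--Petersson measure, and let $\epsilon>0$. With probability tending to $1$ as $g\to\infty$,
$$
g^{1/6-\epsilon}\le B(X)\le g^{0.382}.
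$$
\end{theorem}

In particular Theorems \ref{th:main} and \ref{th:genus} fail for $\beta<1/6$. We do not determine the optimal exponent, which lies between $1/6$ and $\beta_0$.

\medskip

The plan is the following. Section \ref{sec:prelim} restates the problem for a discrete notion of length and deduces the theorems above from the discrete statement. Section \ref{sec:bands} treats a disk with bands attached. Removing a band removes a pair of pants, but it may merge two boundary circles. We reserve a small fraction of the handles, and through them we route the arcs needed to split the circles that become too long. A combinatorial lemma, which is the source of $\beta_0$, shows that few such arcs are needed. Removing bands in batches chosen by a Ramsey-type argument is an idea of \cite{Pa26}, and the reserve of handles is in the spirit of the absorbing method \cite{RRS06}. Section \ref{sec:scales} reduces the general case to this one by induction on the scale.

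\section{Preliminaries}\label{sec:prelim}

The letter $C$ denotes constants that depend at most on $\beta$ and may change from line to line. Logarithms are in base $2$.

\subsection{Cross-metric surfaces}

We use the cross-metric model, see \cite{CHM15}. Let $\Sigma$ be a closed connected surface and $G\subset\Sigma$ a finite graph with $n\ge1$ vertices, all of degree at most $4$. Isolated vertices are allowed. Curves, graphs and boundaries of subsurfaces are taken in general position with respect to $G$, and their \emph{length} is their number of crossings with $G$.

Other graphs $\Gamma\subset\Sigma$ may have components that are circles without vertices. We write $v(\Gamma)$ for the number of vertices of $\Gamma$, and $N(\Gamma)$ for a regular neighborhood that meets $G$ only in one short arc per crossing. To cut along $\Gamma$ is to remove the interior of $N(\Gamma)$.

The \emph{faces} of a compact subsurface $U$ are the components of $U\setminus G$. Distances in $U$, or in a graph, are measured by paths that stay in it. A function on the faces of $U$ is extended to $G\cap U$ by taking the minimum over adjacent faces. For $s>0$, let $\mu^U_s$ be the measure with mass $1/s$ at each vertex of $G$ in $U$ and mass $1$ at each point of $G\cap\partial U$. Its total mass is
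$$
\mu_s(U)=a(U)/s+|\partial U|,
$$
where $a(U)$ is the number of vertices of $G$ in $U$.

We need a discrete coarea inequality. Let $f$ be a function from the faces of $U$ to $\Z\cup\{+\infty\}$ that changes by at most $2$ across each edge. For $t\in\Z$ let $V_t$ be a thin neighborhood of $\{f\le t\}$ in $U$, and let $c_t$ be its frontier in $U$. This is a disjoint union of circles and proper arcs.

\begin{lemma}\label{lem:coarea}
The curves $c_t$ cross $G$ only near vertices of $G$. A vertex $v$ accounts for at most $16$ crossings in total, all with $f(v)\le t<f(v)+4$. Moreover, for every $\tau$,
$$
\sum_{t\le\tau}\big(|c_t|+s\,\#\partial c_t\big)\le 16\,s\,\mu_s^U(V_\tau).
$$
\end{lemma}

\begin{proof}
The curve $c_t$ crosses an edge $e$ near its end $v$ exactly when $f(v)\le t<f(e)$, and $f$ varies by at most $4$ around $v$. In the same way, the endpoints of $c_t$ lie near points $p\in G\cap\partial U$, and each $p$ accounts for at most two endpoints, with $t\ge f(p)$.
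\end{proof}

\subsection{Decomposable surfaces}

\begin{definition}
A compact subsurface is \emph{$L$-decomposable} if its boundary circles have length at most $L$, and if disjoint simple closed curves of length at most $L$ cut it into spheres with at most three holes. Each vertex of $G$ counts as a hole.
\end{definition}

A union of $L$-decomposable surfaces along boundary circles is $L$-decomposable. A neighborhood of a proper arc and of the boundary circles it meets is a pair of pants. Therefore:
\begin{equation}\label{eq:arc}
\parbox{0.85\textwidth}{if the boundary circles of $W$ have length at most $L$, and $W$ cut along a proper arc is $L$-decomposable, then $W$ is $L$-decomposable.}
\end{equation}

A \emph{chopping} of $W$ is a system of disjoint proper arcs, each with both ends on the same boundary circle, such that the ends of two arcs never alternate on a circle. Cutting along these arcs gives the \emph{chopped surface}. A circle that is already short need not be chopped:

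\begin{lemma}\label{lem:forget}
Suppose that a chopping of $W$ gives an $L$-decomposable surface. Let $\gamma$ be a boundary circle of $W$. If on each of the circles into which $\gamma$ is chopped the sides of arcs have total length at most $L-|\gamma|$, then omitting the arcs attached to $\gamma$ still gives an $L$-decomposable surface.
\end{lemma}

\begin{proof}
Represent these arcs by disjoint chords of an abstract disk bounded by $\gamma$. They are the edges of a tree whose vertices are the complementary regions. Root the tree and cut the arcs in order of increasing depth. At any time, each circle consists of parts of $\gamma$ and of sides of arcs bordering a single region. So it has length at most $L$, and \eqref{eq:arc} applies.
\end{proof}

\begin{lemma}\label{lem:full}
A connected subsurface $P$ of diameter at most $d$ contains a graph $\Gamma\supset\partial P$ of degree at most $4$, with $v(\Gamma)\le C(a(P)+|\partial P|)$, whose components have diameter at most $d+2$ and whose complementary components are $4$-decomposable.
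\end{lemma}

\begin{proof}
Take $\partial P$, the frontier of a thin neighborhood of $G\cap P$, and one short arc across this neighborhood for each edge of $G\cap P$. In each face, join the components of the frontier by a minimal system of arcs of length zero. Apart from circles of $\partial P$ of length zero, the result is connected, and it joins adjacent faces by paths of length $1$. A complementary component either misses $G$, or is a disk of perimeter at most $4$ containing at most one vertex.
\end{proof}

Here is the discrete form of our results.

\begin{theorem}\label{th:discrete}
Let $\beta\in(\beta_0,1/2]$.
\begin{enumerate}
\item If $r\ge1$ and all but at most $r^2$ vertices of $G$ lie within distance $r$ of some point, then $\Sigma$ is $Cr^{1-2\beta}n^\beta$-decomposable.
\item If $\Sigma$ has genus $g$ and diameter $d$, then it is $C(d+1)(g+1)^\beta$-decomposable.
\end{enumerate}
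\end{theorem}

Part (2) is proved in Section \ref{sec:bands} and part (1) in Section \ref{sec:scales}.

\subsection{Back to Riemannian surfaces}

\begin{proof}[Proof of Theorems \ref{th:main} and \ref{th:genus}]
We may assume $\beta\le 1/2$. Fix a finite set $Z\subset M$. For small $\epsilon$, take a maximal $\epsilon$-separated set containing $Z$, and perturb the other points into general position. Its Delaunay graph is a triangulation with edges of length at most $3\epsilon$, see \cite[Section 3.2]{CHM15}. Let $G$ be the $1$-skeleton of the Voronoi decomposition, together with the points of $Z$ as isolated vertices.

The Voronoi cells have boundedly many sides and area comparable to $\epsilon^2$, so $n\le CA(M)/\epsilon^2$. A minimizing segment of length $\lambda$ meets at most $C(1+\lambda/\epsilon)$ cells. Hence Theorem \ref{th:discrete} applies with $r=C\rho(M)/\epsilon$ and with diameter at most $Cd/\epsilon$.

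A system of disjoint curves can be isotoped in $M\setminus Z$ so that, outside arbitrarily small disks around the centers of the cells, it runs along the Delaunay edges dual to the edges it crosses. A curve with $k$ crossings then has Riemannian length at most $4\epsilon(k+1)$. Let $L$ be either of the two claimed bounds. We have cut $M$, along curves of length at most $L$, into spheres with at most three holes, the points of $Z$ counting as holes. For $Z=\emptyset$, discarding contractible curves and parallel copies leaves a pants decomposition.

For the $\theta$-width, choose $Z$ so that every ball of radius $\delta$ contains four of its points. Each piece then lies within distance $\delta$ of its boundary. If $\delta$ is small, the piece has area at most $L^2$, and at most two very short arcs joining its boundary circles cut it into a disk $D$ of perimeter at most $4L$. By \cite[Theorem 1.1]{Bal15}, $D$ has a map of the required type, with $\partial D$ as a terminal fiber and with fibers of length at most $2|\partial D|+18\sqrt{A(D)}$. The rest of the piece consists of at most two thin pairs of pants, each a neighborhood of two circles and an arc joining them. Such a pair of pants maps onto a tripod with fibers of length at most $CL$. Gluing these maps gives $W_\theta(M)\le CL$.
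\end{proof}

\begin{proof}[Proof of Theorems \ref{th:hyp} and \ref{th:random}]
The surface $X$ has area $4\pi(g-1)$ and contains an embedded disk of universal radius. In particular $h(X)\le C$. The areas of the concentric balls grow at exponential rate at least $h(X)$ until they reach half the total area. After that, the areas of their complements decay at least at the same rate. Thus $\rho(X)\le C\log g/h(X)$. Apply Theorem \ref{th:main} with $\beta=1/2$, and with some $\beta\in(\beta_0,0.382)$. Theorem \ref{th:random} follows from the second bound and the results of \cite{Mi13,GPY11} quoted above.
\end{proof}

\section{Disks with bands}\label{sec:bands}

A \emph{disk with bands} is an orientable surface $W$ obtained by attaching bands to a disk $\Delta$. Until Subsection \ref{ss:graphs}, the length of a curve in $W$ is the number of times it runs through a band. Choppings and decomposability are defined as before. A boundary circle of $W$ is made of sides of bands, separated by arcs of $\partial\Delta$ that we call \emph{corners}. We read it as a cyclic word whose letters are these sides.

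\subsection{Dismantling cyclic words}

Consider a finite system of cyclic words in pairwise distinct letters. Some of the letters are matched in pairs $\{e,\bar e\}$, called \emph{chords}. To \emph{delete} a chord is to perform
$$
(eA\bar eB)\to(A)(B)\qquad\text{or}\qquad (eA)(\bar eB)\to(AB).
$$
A \emph{split} is a move $(AB)\to(Ax)(By)$, where $A,B$ are nonempty and $x,y$ are new unmatched letters. These moves describe the effect on the boundary of removing a band, and of cutting along an arc from a circle to itself. A split never creates a longer word. By repeated halving,
\begin{equation}\label{eq:halving}
\parbox{0.85\textwidth}{for $\ell\ge8$, a word with $k$ letters can be divided into words with at most $\ell$ letters by at most $4k/\ell$ splits.}
\end{equation}

Call $\beta\in(0,1)$ \emph{attainable} if there is $c>0$ such that the following holds for all large $n$. In any system with at most $n$ letters and no word longer than $n^\beta/10$, all the chords can be deleted with the help of at most $n^{1-c}$ splits, without ever creating a word longer than $n^\beta$.

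\begin{lemma}\label{lem:words}
Every $\beta\in(\beta_0,1)$ is attainable.
\end{lemma}

The proof compares the orders in which two words meet their common neighbors, as in the study of intersection reverse sequences \cite{MT06}.

\begin{proof}
We show that $\beta$ is attainable if $\beta>1/2$, or if $\beta(3-\gamma)>1$ for some attainable $\gamma$. This suffices, because the iterates of $\gamma\mapsto 1/(3-\gamma)$ starting at $1/2$ decrease to $\beta_0$.

Put $\ell=\lfloor n^\beta/20\rfloor$ and $t=\lfloor n^\eta\rfloor$, where $\eta>0$ is small in terms of $\beta$, $\gamma$ and the constant $c$ for $\gamma$. We use the potential
$$
\Psi=\sum_w\max(|w|-\ell,0),
$$
where $|w|$ is the number of letters of the word $w$. After each of the moves below we \emph{normalize}: as long as some word has more than $3\ell$ letters, we split it into halves. Each such split lowers $\Psi$ by $\ell-2$.

\smallskip
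\noindent(a) \emph{A chord has both letters in the same word, or has a letter in a word of length at most $\ell/t$.} Delete it. Then $\Psi$ grows by at most $\ell/t$.

\smallskip
\noindent(b) \emph{Two words share at least $t$ chords.} Delete $t$ of them. Then $\Psi$ grows by at most $\ell$.

\smallskip
\noindent(c) \emph{There are distinct words
\begin{gather*}
f=(a_1F_1a_2F_2\cdots a_tF_t),\qquad g=(b_tG_{t-1}b_{t-1}\cdots G_1b_1G_t),\\
h_i=(\bar a_iA_i\bar b_iB_i)\qquad(1\le i\le t),
\end{gather*}
such that the numbers $|A_i|$ differ by at most $3\ell/t$.} Delete the chords of $a_1,b_1,a_2,b_2,\ldots$ in this order. The result consists of the $t$ words $(F_iA_{i+1}G_iB_i)$, with indices modulo $t$. Comparing the $i$-th of them with $h_i$, we see that $\Psi$ grows by at most $|f|+|g|+3\ell\le9\ell$. Once $b_i$ is deleted, the first $i-1$ of these words are complete, and the other letters involved so far belong to $f$, $g$, $A_1$ or $B_i$. So no intermediate word is longer than $15\ell$.

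\smallskip
\noindent(d) \emph{None of the above applies and at least $n/t$ chords remain.} Use the following claim.

\begin{claim}\label{cl:block}
In this situation, if there are at most $2n$ letters, one can delete at least $t^2\ell/2$ chords with at most $2\ell$ splits, without increasing $\Psi$ and without creating a word longer than $3\ell$.
\end{claim}

\noindent(e) \emph{Fewer than $n/t$ chords remain.} Delete any chord. Then $\Psi$ grows by at most $\ell$.

\smallskip
Granting the claim, the total growth of $\Psi$ is at most $4\ell n/t$, and initially $\Psi\le n$. So there are at most $5n/t$ normalizing splits, and at most $n/t$ splits in moves (d). In particular there are never more than $2n$ letters. No word is ever longer than $15\ell\le n^\beta$. This proves the lemma with $c=\eta/2$.
\end{proof}

\begin{proof}[Proof of Claim \ref{cl:block}]
At most $2nt/\ell$ words contain letters of chords. Join two of them by an edge if they share a chord, and fix one chord for each edge. This simple graph has at least $n/t^2$ edges, hence average degree at least $\ell/t^3$. If $\beta>1/2$ and $\eta$ is small, this exceeds the number of vertices, so case (d) does not occur. Assume from now on that $\beta\le1/2$, so that $\ell^2\le n$.

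By convexity, some word $f$ is the origin of at least $\ell^2/(2t^6)$ paths $f,h,g$ with $g\ne f$. Put
$$
b=\left\lfloor\frac{\ell^3}{16\,t^{11}n}\right\rfloor .
$$
Since $\beta>1/3$, we have $1\le b\le\ell$. Write each word linearly and divide it into at most $b$ intervals of at most $4\ell/b$ letters. A path $f,h,g$ determines a pair $(I,J)$: the interval of $f$ where its first chord starts, and the interval of $g$ where its second chord ends.

Fix $g$. Write each common neighbor of $f$ and $g$ as $(\bar aA\bar bB)$, where $a$ lies in $f$ and $b$ in $g$, and sort the common neighbors into $t$ classes according to $|A|$, up to $3\ell/t$. List a class in the order given by $f$. As (c) does not apply, the positions in $g$ have no decreasing subsequence of length $t$. So they form fewer than $t$ increasing subsequences, and each of these determines fewer than $2b$ pairs $(I,J)$. Summing over $g$, at most $4bt^3n/\ell$ pairs occur.

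Call a pair \emph{rich} if it comes from at least $t^2$ paths. The other pairs account for at most $4bt^5n/\ell\le\ell^2/(4t^6)$ paths. Hence there is an interval $I$ of $f$ whose rich pairs account for at least $\ell^2/(4t^6b)\ge t^2\ell$ paths. Select at most $\ell$ of these rich pairs $(I,J)$, still accounting for at least $t^2\ell$ paths. A chord is the second chord of at most two paths, so we can select $m=\lceil t^2\ell/2\rceil$ distinct second chords.

Now form a subsystem. It contains the at most $4\ell/b$ words adjacent to $f$ through a chord starting in $I$. Each selected interval $J$ that is not contained in one of them is turned into a separate word, by at most one split, and added to the subsystem. The subsystem has at most $5\ell$ words and at most $17\ell^2/b$ letters, and it contains both letters of each selected chord.

Group the other letters of the subsystem into as few blocks as possible, each made of at most $5\ell/b$ consecutive letters. Regard each block as a single unmatched letter. There are now at most $4m+10\ell\le3t^2\ell$ letters. Put $n'=6t^2\ell$. Use \eqref{eq:halving} to make all words no longer than $(n')^\gamma/10$, and then use the attainability of $\gamma$ to delete the selected chords. This takes at most $40(n')^{1-\gamma}+(n')^{1-c}\le\ell$ splits, if $\eta$ is small. From the end of the halving on, the number of original letters in any word of the subsystem is at most
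$$
\frac{5\ell}{b}\,(6t^2\ell)^\gamma\le C\,t^{13}\,n\,\ell^{\gamma-2}\le\ell,
$$
because $\beta(3-\gamma)>1$ and $\eta$ is small. So these words end up contributing nothing to $\Psi$, and the other words have not become longer.
\end{proof}

\subsection{Routing arcs through a reserve of handles}

The next lemma realizes arbitrary splits by short disjoint arcs.

\begin{lemma}\label{lem:routing}
Let $W$ be a disk with at most $12h$ bands, of genus $h$ large enough, and let $2\le N\le h/\log^3h$. There is a set $\mathcal H$ of at most $CN\log^2h$ bands with the following property. Any family of at most $N$ disjoint pairs of points in the corners of $W$ can be joined by disjoint proper arcs of $\Delta\cup\mathcal H$, each of length at most $C\log^4h$.
\end{lemma}

\begin{proof}
Let $q$ be a power of $2$ between $C_0N\log N$ and $2C_0N\log N$, where $C_0$ is a large absolute constant.

\smallskip
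\noindent{\it Step 1: short disjoint handles.} The argument is related to those of \cite{ADDJS93,BPS12}. Divide the feet of the bands into at most $h/4$ groups of at most $100$ consecutive feet. Enclose the groups in disjoint half-disks along $\partial\Delta$. The half-disks and the bands are the vertices and edges of a graph.

Remove any set of at most $h/1000$ vertices, and thus at most $h/10$ edges. In what remains, take a maximal set of edges containing no cycle of length at most $2\log h+2$. It has at most $h/2$ edges, since a graph with $v$ vertices and $2v$ edges has a cycle of length at most $2\log v+2$. Each of the other edges closes a short cycle. These cycles are independent, so they span a subspace of codimension at most $h/10+h/2<h$ in $H_1(W;\Z/2)$. The intersection form has rank $2h$, so this subspace is not isotropic, and two of the short cycles have odd intersection number.

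Their union is connected and has positive genus. A spanning tree of it, together with two suitable further edges, therefore has a one-holed torus as a regular neighborhood. This torus uses $O(\log h)$ vertices and edges. Repeating the argument, we find $2q-1$ such tori in the interior of $W$, no two of which meet the same half-disk. Let $\mathcal H$ be the set of bands they use.

Now consider the given points. Each of them, and a point on the boundary of each torus, can be joined to the center of $\Delta$ by a path of length $O(\log h)$ in $\Delta\cup\mathcal H$ that avoids the interiors of the tori. Indeed at most one torus is in the way, and one can follow its boundary. Choose shortest such paths forming a tree with these points as leaves, and thicken the tree to a disk $\Delta_0$.

We obtain a disk with the given points on its boundary and with $2q-1$ tori attached along disjoint arcs. View each torus as two bands with alternating feet. It suffices to find disjoint arcs in this surface that each run $O(\log^3N)$ times through these new bands.

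A family of parallel strands will be called a \emph{cable}. When drawing strands in $\Delta_0$, we may let two cables cross next to an unused torus, provided that no strand separates the crossing from the torus. The crossing is then removed by sending one cable through each of its two bands.

\smallskip
\noindent{\it Step 2: gathering the points.} Number the tori along $\partial\Delta_0$. The even ones divide the boundary, cut at a base point, into $q$ intervals, each containing one odd torus. Start a red strand at each given point and a blue strand at each odd torus. In each interval, lead the red strands that start after the odd torus around it, along the boundary, so that they come before it. Each interval now emits a red cable $R$ followed by a blue cable $B$.

Two consecutive intervals emit $R_1B_1R_2B_2$. Crossing $B_1$ and $R_2$ at the even torus between them gives $R_1R_2B_1B_2$, and we treat the two intervals as one. After $\log q$ rounds of merging in pairs, all red strands precede all blue ones, and each strand has run $O(\log N)$ times through a band. Thicken the blue strands and regard them as parts of the odd tori. We are left with a disk whose boundary carries first the red ends, and then $q$ unused tori. Each passage through one of these tori costs $O(\log N)$.

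\smallskip
\noindent{\it Step 3: sorting.} Lead the red cable along the boundary, past these tori. View it as a stack whose top is nearest to the boundary. At each torus we may exchange a top block of strands with the block just below it. We sort by divide and conquer, compare \cite{BGH08}.

If the top $k$ strands are divided into two classes, the classes can be separated by $O(k)$ exchanges, each strand taking part in $O(\log k)$ of them. To see this, treat the top half, exchange the halves, treat the other half, and rearrange the four resulting blocks by boundedly many exchanges. To put the top $k$ strands in a prescribed order, separate the first half of the order from the second, and sort each half while it is on top. This takes $O(k\log k)$ exchanges, each strand taking part in $O(\log^2k)$ of them.

So if $C_0$ is large, we can make the two strands of each pair adjacent, and then join them.
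\end{proof}

\subsection{Chopping a disk with bands}

\begin{proposition}\label{pr:bands}
Let $\beta\in(\beta_0,1)$ and $h\ge2$. Every disk with bands of genus at most $h$ has a chopping such that:
\begin{enumerate}
\item each arc has length at most $C\log^4h$, and a boundary circle of length $k$ carries at most $2k$ arcs, and none if $k\le2$;
\item each circle of the chopped surface contains at most $Ch^\beta$ sides of arcs;
\item the chopped surface is $C_1h^\beta$-decomposable, where $C_1$ depends only on $\beta$.
\end{enumerate}
\end{proposition}

\begin{proof}
\noindent{\it Reduction to few bands.} Apply the following operations as long as possible.
\begin{enumerate}
\item[(i)] If both sides of a band lie on circles with at most two letters, remove the band. The resulting circle has at most two letters.
\item[(ii)] Suppose that one side of a band is the only letter of its circle, and that the other side $e$ lies on a circle with at least three letters. The feet of this band are consecutive. Cut along an arc of $\Delta$ from the beginning of the corner before $e$ to the end of the corner after $e$. This removes an annulus and erases the letter $e$.
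\end{enumerate}
Operation (i) never involves a circle with three or more letters. So the arcs of (ii) form a chopping of the original surface, and they can be cut before any band is removed. By their choice, each corner of the chopped surface contains at most one side of an arc, except on the annuli, whose circles contain at most three. By \eqref{eq:arc} it is enough to treat the reduced surface, provided that only its circles with at least three letters are chopped further.

The reduced surface has the same genus, and we may assume that this genus is $h$ if it is at least $2$. Suppose it has $k\ge1$ bands and $F$ boundary circles, $F_2$ of which have two letters. No circle has one letter, and no band has both sides on circles with two letters. Thus $2F_2\le k$ and
$$
F\le F_2+\frac{2k-2F_2}{3}\le \frac{5k}{6}.
$$
Euler's formula gives $2h\ge k+1-F$, so $k\le12h$. If $h$ is less than a constant $h_0$, we remove the bands one at a time and conclude by \eqref{eq:arc}, taking $C_1\ge 24h_0$.

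\smallskip
\noindent{\it General case.} Let $h\ge h_0$ and argue by induction on $h$. Fix $\gamma\in(\beta_0,\beta)$ and put $n=48h$. Use \eqref{eq:halving} to make all boundary words no longer than $n^\gamma/10$. These preliminary splits will complete the chopping. By Lemma \ref{lem:words} there is $c\in(0,1)$ such that any set of bands can then be deleted, with words of at most $n^\gamma$ letters, and with at most $h^{1-c}$ splits including the preliminary ones.

Let $\mathcal H$ be given by Lemma \ref{lem:routing} for $N=3\lceil h^{1-c}\rceil$, and take as chords the bands outside $\mathcal H$. Each split prescribes two points in the corners. The words depend only on the ends of the arcs already cut, and not on their routes. So all these pairs of points are known before any arc is drawn.

For each split, choose two more points, immediately on either side of its first end. Pair them with points of a fixed small interval $O$ of a corner, containing no end of a split. Lemma \ref{lem:routing} joins all the pairs by disjoint arcs in $\Delta\cup\mathcal H$. We cut only along the arcs of the splits, and we call the other arcs \emph{connectors}.

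Carry out the splits and deletions in order. Each letter has length at most $C\log^4h$. Hence (1) and (2) hold, and after the chopping all circles have length at most $Ch^\gamma\log^4h$. By \eqref{eq:arc} it remains to decompose the last surface $Y$, which is $\Delta\cup\mathcal H$ cut along the arcs of the splits. Its genus is at most $\#\mathcal H\le h_1:=\lfloor h^{1-c/2}\rfloor$.

The surface $Y$ is a union of disks, coming from $\Delta$, joined by strips, coming from $\mathcal H$. If there is at least one split, each disk touches a side of an arc. Following this side and then a connector, we reach $O$ by a path in $Y$ of length at most $C\log^4h$. So the graph of disks and strips has a spanning tree of depth at most $C\log^4h$. This tree makes $Y$ a disk with bands. For the new band structure, the induction hypothesis and Lemma \ref{lem:forget} show that $Y$ is decomposable with lengths at most
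$$
C(h^\gamma+h_1^\beta)\log^4h+C_1h_1^\beta .
$$
Returning to the original length multiplies this bound by at most $C\log^4h$. For $h_0$ large, independently of $C_1$, the result is at most $h^\beta+C_1h^\beta/2\le C_1h^\beta$.
\end{proof}

\subsection{Graphs of small diameter}\label{ss:graphs}

We return to the length defined by $G$.

\begin{corollary}\label{co:graph}
Let $\beta\in(\beta_0,1)$, $R\ge1$ and $h\ge2$. Let $K\subset\Sigma$ be a connected graph such that $N(K)$ has genus at most $h$. Suppose that $K$ has a spanning tree in which simple paths have length at most $R$, and that the other edges have length at most $R$. Mark some boundary circles of $N(K)$ that run along simple cycles of $K$, and suppose that the unmarked ones have length at most $D$.

Then the marked circles can be chopped, by arcs of length at most $CR\log^4h$, into circles of length at most $CRh^\beta$, so that the chopped surface is $(D+CRh^\beta)$-decomposable. A marked circle with $k$ edges outside the tree carries at most $2k$ arcs, and none if $k\le2$.
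\end{corollary}

\begin{proof}
The neighborhood of the tree is a disk, and the other edges give bands. Apply Proposition \ref{pr:bands} with an exponent in $(\beta_0,\beta)$. Isotope all the arcs and curves simultaneously so that in the disk they follow simple paths of the tree. One that runs $k$ times through a band then has length at most $(2k+1)R$.

On each chopped circle, the sides of arcs have total length at most $CRh^\beta$. A circle coming from a marked one consists of such sides, of at most $Ch^\beta$ sides of bands, and of simple paths of the tree between them. So it has length at most $CRh^\beta$. The arcs on unmarked circles are omitted by Lemma \ref{lem:forget}.
\end{proof}

Applying this to the graph of Lemma \ref{lem:full} for $P=\Sigma$, with a shortest path tree and no marked circle, proves Theorem \ref{th:discrete}(2).

\section{Surfaces of small essential radius}\label{sec:scales}

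In this section we prove Theorem \ref{th:discrete}(1). The genus may be much larger than $n/r^2$, so we apply Corollary \ref{co:graph} one scale at a time.

\subsection{Scales and pieces}

Fix $\beta\in(\beta_0,1/2]$ and $r_0\in[1,\sqrt n]$. Let $\lambda$ be large in terms of $\beta$. The constants $C$ below do not depend on $\lambda$. Define
$$
\varphi_j=n/r_j^2,\qquad \Lambda_j=(\lambda+\log\varphi_j)^{10},\qquad r_{j+1}=r_j/\Lambda_j .
$$
Then $\Lambda_j\le\Lambda_{j+1}\le2\Lambda_j$. Let $J$ be the first index with $r_J<1$.

\begin{definition}
A \emph{piece of level $j$} is a connected subsurface $P$ with $\mu_{r_j}(P)\le14n/r_j$ which is
\begin{itemize}
\item either \emph{round}: its diameter is at most $8r_j\Lambda_j^3$,
\item or \emph{thin}: each of its balls of radius $r_j\Lambda_j^3$ has $\mu^P_{r_j}$-measure at most $r_j$.
\end{itemize}
\end{definition}

\subsection{Subdivision of a piece}

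\begin{proposition}\label{pr:subdiv}
Let $P$ be a piece of level $j<J$, and write $r=r_j$, $s=r_{j+1}$, $\Lambda=\Lambda_j$. There is a graph $\Gamma$ of degree at most $4$, with $\partial P\subset\Gamma\subset P$, such that:
\begin{enumerate}
\item its \emph{mass} $m(\Gamma):=|\Gamma|+s\,v(\Gamma)$ is at most $3\mu_s(P)$;
\item each component of $\Gamma$ has diameter at most $Cr\Lambda^3$;
\item the components of $P$ cut along $\Gamma$ are pieces of level $j+1$.
\end{enumerate}
\end{proposition}

We combine region growing \cite{LR99} with the cones of Elkin, Emek, Spielman and Teng \cite{EEST08}.

\begin{proof}
Put $\Lambda'=\Lambda_{j+1}$ and $T=\lceil s\Lambda'^3\rceil$, so that $r\Lambda^2\le T\le9r\Lambda^2$. Note that $\mu_s(P)\le n/s+14n/r\le2n/s$.

\smallskip
\noindent{\it Carving cones.} Let $U$ be a subsurface with $\mu_s(U)\le14n/s$. Let $u$ be a function from its faces to $\{0,\ldots,T+2\}$ that changes by at most $1$ across each edge. Suppose that the ball of radius $T$ around a point $x$ has $\mu^U_s$-measure more than $s$. Apply Lemma \ref{lem:coarea} to
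$$
f=d_U(x,\cdot)-u .
$$
For $t\ge T$ the set $V_t$ contains this ball, so its measure lies between $s$ and $14\varphi_{j+1}s$. Among $\Lambda'$ consecutive intervals of length $\lfloor T/\Lambda'\rfloor$ in $[T,2T]$, there is thus one over which this measure at most doubles. In that interval there is $t$ with
\begin{equation}\label{eq:cone}
|c_t|+s\,\#\partial c_t\le\mu^U_s(V_t)/100 .
\end{equation}
We call this $V_t$ a \emph{cone}. The function $f$ does not increase along shortest paths towards $x$. So the cone is connected and has diameter at most $7T\le8s\Lambda'^3$. To \emph{carve} it is to add $c_t$ to $\Gamma$ and remove $V_t$ from $U$. When no point $x$ as above is left, all components of $U$ satisfy the thinness condition of level $j+1$.

In both cases below, $\Gamma$ starts with mass at most $2\mu_s(P)$, and all additions other than frontiers of cones have total mass at most $|\Gamma|/100$. The complementary components have total measure at most $a(P)/s+2m(\Gamma)$. So by \eqref{eq:cone}, at any time,
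$$
m(\Gamma)\le2\mu_s(P)+\frac{\mu_s(P)+2m(\Gamma)}{100}+\frac{m(\Gamma)}{100}.
$$
This gives (1). It also shows that
\begin{equation}\label{eq:total}
\text{the complementary components have total measure at most } 7\mu_s(P)\le14n/s .
\end{equation}
Hence carving is always legitimate. It stops because each cone has measure more than $s$, and then (3) holds. It remains to arrange (2).

\smallskip
\noindent{\it First case: $P$ is thin.} Start with $\Gamma=\partial P$ and carve cones with $u=0$ as long as possible. Fix $x\in\Gamma$ and put $\omega=2^{-d_P(x,\cdot)/8T}$. Since $P$ is thin and $\mu^P_s\le\Lambda\mu^P_r$,
$$
\int\omega\,d\mu_s^P\le\Lambda r+2^{-\Lambda/72}\cdot 2n/s\le2\Lambda r .
$$
Let $X$ be the sum of $\omega$ over $\Gamma\cap G$. On each cone $\omega$ varies by a factor at most $2$. So \eqref{eq:cone} gives $X\le2\Lambda r+\frac{2}{100}(2\Lambda r+2X)$, whence $X\le3\Lambda r$.

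If the component of $x$ had length more than $6\Lambda r$, it would have more than $6\Lambda r$ crossings within distance $6\Lambda r+1\le 8T$ of $x$. There $\omega\ge1/2$, a contradiction. So all components have length at most $6\Lambda r$.

\smallskip
\noindent{\it Second case: $P$ is round.} Put $R=8r\Lambda^3$. Choose a small circle $o$ of length zero bounding a disk in $P$, and apply Lemma \ref{lem:coarea} to the distance from $o$. For some residue class modulo $T$, the curves $c_t$ with $t\ge0$ in this class have total mass at most $\mu_s(P)$. Let $\Gamma$ consist at first of these curves, $\partial P$ and $o$.

They divide $P$, minus the disk, into at most $3R/T$ \emph{slabs}. The \emph{bottom} of a slab is the part of its boundary shared with the previous slab, or $o$ for the first one. On each slab let $u$ be the distance to its bottom, so that $u\le T+2$. We keep this function fixed, and maintain the following property of the uncarved part of each slab, cut along $\Gamma$:
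\begin{equation}\label{eq:descend}
\parbox{0.85\textwidth}{each face with $u>0$ shares an edge with a face where $u$ is smaller, and each face with $u=0$ touches the bottom.}
\end{equation}
Carving a cone preserves \eqref{eq:descend}, because $f$ does not decrease along a step that lowers $u$.

We treat the slabs from the last to the first, carving cones in each as long as possible. At any time, the \emph{active region} consists of the uncarved part of the current slab and of all the slabs below it. From a point of $\Gamma$ on the boundary of the active region we can draw a \emph{leg}: an arc that descends to the bottom by \eqref{eq:descend}, crosses it, descends through the next slab, and so on until it reaches $o$. Apart from its starting point, a leg meets $\Gamma$ only at the bottoms of the slabs. So it has mass at most $10R$. Cutting along a leg preserves \eqref{eq:descend}, since one can descend along either of its sides.

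Put $\ell=\lceil1000R\rceil$. At the start, and after each carving, we apply the following rule as long as possible:
\begin{quote}
if a point $y$ of $\Gamma$ on the boundary of the active region lies in a component of length at least $\ell$, and its distance to $o$ in $\Gamma$ exceeds $3\ell$, add a leg from $y$.
\end{quote}
Charge this leg to $\ell$ crossings of $\Gamma$ with $G$ that lie within distance $\ell$ of $y$ in $\Gamma$. They were at distance more than $2\ell$ from $o$ before the leg was added, and they are at distance less than $2\ell$ afterwards. So no crossing is charged twice. The legs thus have total mass at most $|\Gamma|/100$, and the rule applies only finitely many times.

Whenever the rule is exhausted, every point of $\Gamma$ either lies in a component of length less than $\ell$, or is within distance $5\ell$ of $o$ in $\Gamma$. This holds at the start, when all of $\Gamma$ borders the active region. After a carving, the new frontier and the new legs border the active region, so the rule covers them. An older component of length less than $\ell$ either remains a component, or lies within distance $\ell$ of these new parts. This proves (2).
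\end{proof}

\subsection{Induction on the scale}

\begin{proposition}\label{pr:induction}
There is $C_2$, depending only on $\beta$ and $\lambda$, with the following property. Put $D=C_2r_0^{1-2\beta}n^\beta$. Every piece $P$ of level $j\le J$ has a chopping by at most $\Lambda_j^3\,\mu_{r_j}(P)/r_j$ arcs, each of length at most $r_j\Lambda_j^4$, such that the chopped surface has boundary circles of length at most $D$ and is $2D$-decomposable.
\end{proposition}

\begin{proof}
We argue by descending induction on $j$, and write $r,\Lambda,\varphi$ for $r_j,\Lambda_j,\varphi_j$. A thin piece of level $J$ misses $G$, since $r_J<1$ and every atom of its measure has mass at least $1$. It is therefore $0$-decomposable. For a round piece of level $J$, let $\Gamma$ be given by Lemma \ref{lem:full}. For $j<J$, let $\Gamma$ be given by Proposition \ref{pr:subdiv}. In both cases
\begin{equation}\label{eq:vertices}
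v(\Gamma)\le C\Lambda^2\mu_r(P)/r\le C\Lambda^2\varphi,
\end{equation}
and the components of $\Gamma$ have diameter at most $Cr\Lambda^3$.

If $j<J$, chop each complementary piece by the induction hypothesis, and add the arcs to $\Gamma$. By \eqref{eq:total} there are at most $C\Lambda^5\varphi$ of them. Each has length at most $16r\Lambda^3$ and has both ends on the same component of $\Gamma$. Call the resulting graph $\Gamma^+$, with $\Gamma^+=\Gamma$ if $j=J$. The surface $P$ cut along $\Gamma^+$ has boundary circles of length at most $D$ and is $2D$-decomposable.

Let $K$ be a component of $\Gamma^+$, with a vertex added if it has none. Choose as spanning tree a shortest path tree of $K\cap\Gamma$. Mark the boundary circles of $N(K)$ that are, up to a thin collar, circles of $\partial P$. Fix $\gamma\in(\beta_0,\beta)$ and apply Corollary \ref{co:graph} with exponent $\gamma$ and with
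$$
R=Cr\Lambda^3,\qquad h=C\Lambda^5\varphi .
$$

For $\lambda$ large, the arcs we obtain have length at most $CR\log^4h\le r\Lambda^4$. Each edge of $\Gamma$, and each circle of $\Gamma$ without vertices, contains at most one edge of $K$ outside the tree. So the total number of arcs, over all $K$, is at most $Cv(\Gamma)$. By \eqref{eq:vertices} this is at most $\Lambda^3\mu_r(P)/r$.

Finally, $\Lambda$ is a power of $\lambda+\log\varphi$, and $\gamma<\beta\le1/2$. So for $C_2$ large, independently of $j$,
$$
CRh^\gamma\le C_2\,r\varphi^\beta=C_2\,r^{1-2\beta}n^\beta\le D .
$$
Thus $\partial P$ is chopped into circles of length at most $D$, and each chopped $N(K)$ is $2D$-decomposable. Gluing these to $P$ cut along $\Gamma^+$ completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:discrete}(1)]
If $20r\ge\sqrt n$, take $r_0=\sqrt n$. Then $\Sigma$ is a thin piece of level $0$ without boundary, and Proposition \ref{pr:induction} gives the result.

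Otherwise take $r_0=20r$, and apply Lemma \ref{lem:coarea} to the distance from the given point. For $r+4\le t\le2r+5$, the crossings of $c_t$ come only from the at most $r^2$ distant vertices. So one of these curves has length at most $16r$. The corresponding set $V_t$ is a round piece of level $0$. The components of its complement have $\mu_{r_0}$-measure at most $r^2/r_0+16r\le r_0$, so they are thin pieces of level $0$. By Proposition \ref{pr:induction} and Lemma \ref{lem:forget}, all these pieces are $(2D+16r)$-decomposable, and hence so is $\Sigma$. Since $r\le r^{1-2\beta}n^\beta$, this is the required bound.
\end{proof}

\end{document}
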